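\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\bA}{\mathbb A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title{On rigidity and instability of a spherical bubble \\ collapsing in incompressible fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study an empty bubble shrinking to a point in a three-dimensional incompressible fluid.
For potential flows of an ideal fluid, with or without surface tension, we prove that Rayleigh's spherical solution is the only one which collapses with a limiting shape.
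The limit is allowed to be any smooth set, of any topology.
The same conclusion holds if the bubble merely stays uniformly star-shaped and between two close concentric spheres.
No bound on the velocity is assumed.
For the Navier--Stokes equations at high Reynolds and Weber numbers, we prove that a shape perturbation of size $\varepsilon$ destroys the roundness or the smoothness of the bubble while its radius is still at least of order $\varepsilon^{4/5}$.
The proofs rest on a monotone combination of a relative energy and a relative virial, and on a symmetry theorem for self-similar profiles.
\end{abstract}

\section{Introduction} \label{SI}

Let a bounded open set $B(t)\subset\R^3$, the bubble, be surrounded by a liquid of unit density occupying the connected set $\Omega(t)=\R^3\setminus\overline{B(t)}$. The motion is governed by
\begin{equation} \label{ENS}
\begin{aligned}
\partial_tu+(u\cdot\nabla)u-\Div\mathbb S(u,p)&=0,\quad \Div u=0 &&\text{in }\Omega(t),\\
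\mathbb S(u,p)N&=\sigma HN,\quad u\cdot N=V &&\text{on }\Gamma(t)=\partial B(t).
\end{aligned}
\end{equation}
Here $\mathbb S(u,p)=-p\,\mathrm{Id}+2\mu\mathbb D(u)$, and $\mathbb D(u)$ is the symmetric part of $\nabla u$. The unit normal $N$ points into the liquid, $V$ is the normal velocity, and $H$ is the sum of the principal curvatures, positive for a ball. At infinity the liquid is at rest and has pressure $P$. The constants $\mu$, $\sigma$, $P$ are nonnegative.

Solutions are classical. The surface moves smoothly, $u$ and $p$ are smooth up to it, and
\[
u\in H^2,\qquad \partial_tu,\ \nabla p\in L^2,\qquad p-P\in L^6
\]
locally uniformly in time. If $\mu>0$ we ask this only for $t>0$, with $u$ continuous in $L^2$ and $\Gamma$ continuous in $C^1$ at $t=0$. A \emph{potential flow} is a solution with $\mu=0$ and $u=\nabla\phi$, where $\phi$ is single-valued and tends to zero at infinity. Every flow with $\mu=0$ starting from rest is of this kind.

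The word collapse has two meanings for \eqref{ENS}. Giga and Gu \cite{GG} constructed viscous bubbles with surface tension whose boundary touches itself with bounded curvature. In the theory of cavitation it means that the bubble disappears. The basic example is the spherical solution of Rayleigh \cite{R}, whose radius behaves like $(T-t)^{2/5}$ and which concentrates all of its energy at one point. Our aim is to decide whether this can happen without exact spherical symmetry.

We write $\BB_\varrho(\xi)$ for an open ball, and omit $\xi$ if it is the origin. Let $\bar x(t)$ be the barycenter of $B(t)$, and define $\ell(t)$ by $|B(t)|=4\pi\ell(t)^3/3$.

\begin{definition} \label{DR}
A bubble $B$ is \emph{$\delta$-round} if $\BB_\varrho(\xi)\subset B\subset\BB_{(1+\delta)\varrho}(\xi)$ for some $\xi$ and $\varrho$. It is a \emph{$\delta$-round graph} if in addition $N\cdot(x-\xi)\ge\varrho/2$ on $\partial B$.

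A family $B(t)$ has an \emph{asymptotic shape} if $(\Gamma(t)-\bar x(t))/\ell(t)$ converges in $C^1$, as a normal graph, to the boundary of a smooth bounded open set $B_\infty$ with connected exterior.
\end{definition}

Every convex $\delta$-round set is a $\delta$-round graph. A $\delta$-round graph may have slopes of order one and arbitrarily large curvature.

\begin{thm} \label{TMain}
There is an absolute constant $\delta_0>0$ with the following property. Consider a potential flow on $[0,T)$, $T<\infty$, with any $\sigma\ge0$ and $P\ge0$, such that $\operatorname{diam}B(t)\to0$ as $t\uparrow T$. Assume one of the following conditions.
\begin{enumerate}
\item[(i)] $B(t)$ has an asymptotic shape.
\item[(ii)] $B(t)$ is a $\delta_0$-round graph for all $t$ close to $T$.
\end{enumerate}
Then for every $t\in[0,T)$ the bubble is a ball with a fixed center, and $u$ is radial.
\end{thm}

In physical terms, the smallest departure from symmetry prevents a round collapse. It cannot be compensated by any tuning of the initial shape or of the initial potential, and no other shape can take the place of the sphere.

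The second theorem allows viscosity and vorticity, and it finds the radius at which roundness is lost. We choose units in which the unperturbed bubble has initial radius one and inward wall speed $q_0\ge0$, with
\begin{equation} \label{EUnit}
q_0^2+\tfrac23P=1.
\end{equation}
Then $1/\mu$ and $1/\sigma$ are the Reynolds and Weber numbers. The case $q_0=0$ is Rayleigh's problem of a liquid released from rest.

\begin{thm} \label{TVis}
There is an absolute constant $M$ with the following property. Let $f\ne0$ be a finite sum of spherical harmonics of degree at least two. Then there are $\delta,c,\varepsilon_0>0$, depending only on $f$, such that the following holds. Let $0<\varepsilon\le\varepsilon_0$, assume \eqref{EUnit}, and consider a solution of \eqref{ENS} with
\begin{equation} \label{EData}
B(0)=\{|x|<1+\varepsilon f(x/|x|)\},\qquad
\mu+\sigma+\big\|u(0)+q_0x/|x|^3\big\|_{L^2(\Omega(0))}^2\le\varepsilon^M .
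\end{equation}
If $B(t)$ is $\delta$-round for all $t\in[0,t_1]$, then $\ell(t_1)\ge c\,\varepsilon^{4/5}$.
\end{thm}

Theorem~\ref{TApp} gives a more precise version, which shows that $\varepsilon^{4/5}$ is the scale at which the deformation reaches order one. For fixed $\mu>0$ and $\sigma\ge0$, it follows that the last stage of every inertial spherical collapse is nonlinearly unstable (Corollary~\ref{CVis}).

We do not determine what happens after roundness is lost. The bubble may splash, rebound, or shrink without a limiting shape. Theorem~\ref{TVis} also says nothing about perturbations which are too small, compared with $\mu$ and $\sigma$, to satisfy \eqref{EData}.

Let us describe the proof of Theorem~\ref{TMain}. The hypotheses control no derivative of the velocity, so we use only identities that close at the level of the energy. Under (ii), the conservation laws determine the rate and the center of the collapse. We then compare the flow with Rayleigh's by a relative energy. This quantity oscillates, but it becomes monotone, up to low spherical harmonics, once we subtract a virial built on the field $x-R^3x/|x|^3$. This field has constant divergence and vanishes on the reference sphere of radius $R$. The low harmonics obey ordinary differential equations whose admissible solutions all grow. A bounded relative energy must therefore vanish. Under (i), the virial identity rules out a loss of energy in the blow-up limit, so the limit is a self-similar solution. A maximum principle shows that its profile is a ball, and this brings us back to (ii).

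The linear instability of Rayleigh's solution was found by Birkhoff \cite{Bi} and by Plesset and Mitchell \cite{PM}, who obtained the relative growth $R^{-5/4}$. Prosperetti and Seminara \cite{PS} found that a small viscosity does not remove it. Benjamin and Ellis \cite{BE} observed that a nonzero Kelvin impulse obstructs a spherical collapse. That obstruction is absent for a liquid starting from rest. Jets in non-spherical collapse were computed in \cite{PC}, and viscous spherical collapse was analyzed by Zababakhin \cite{Z}. We know of no earlier nonlinear rigidity or instability theorem for Rayleigh's solution.

Rigorous results on singularities have mostly concerned self-intersection; see \cite{CCFGG,CS,GG}. Recently Luo and Yang \cite{LY1,LY2} constructed Euler flows in which a toroidal cavity collapses onto a circle. Chen, Walsh and Wheeler \cite{CWW} constructed self-similar implosions of planar hollow vortices, with circulation and a gas inside. Theorem~\ref{TMain} shows that collapse of an empty cavity to a point in space is far more rigid.

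Several of our tools are known. The impulse and virial identities for bubbles are classical \cite{B,LH}. Virial identities were used for equipartition of energy and for Rayleigh--Taylor growth in \cite{AZ}. Relative energies containing a tilt excess appear in \cite{FH}. The sign of the pressure gradient is obtained as in \cite{Wu}, and our symmetry theorem is in the spirit of \cite{Se}. Theorem~\ref{TVis} follows the scheme of Grenier \cite{Gr}, which combines an approximate solution of high order with a crude energy estimate.

Section~\ref{SC} collects the conservation laws. Section~\ref{SR} proves rigidity for nearly round bubbles. Section~\ref{SA} treats asymptotic shapes and completes the proof of Theorem~\ref{TMain}. Section~\ref{SV} is devoted to viscous fluids.

\section{Conservation laws} \label{SC}

In Sections~\ref{SC}--\ref{SA} the flow is potential, so that
\[
\partial_t\phi+\tfrac12|u|^2+p=P\ \text{ in }\Omega,\qquad p=-\sigma H\ \text{ on }\Gamma.
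\]
We write $r=|x|$, $\omega=x/r$, $\tau=T-t$ and $u_N=u\cdot N$. The symbol $\oint$ denotes the integral over $\Gamma$, and $\|\cdot\|$ is the norm of $L^2(S^2,d\omega)$. We often use $\oint HX\cdot N=\oint\Div_\Gamma X$.

Let $v$ be the gradient of a harmonic function in $\Omega$ vanishing at infinity. The tensor $v\otimes v-\frac12|v|^2\mathrm{Id}$ is divergence free. Hence, for smooth fields $X$ with bounded gradient,
\begin{equation} \label{ERel}
\oint\Big((v\cdot X)v_N-\tfrac12|v|^2X\cdot N\Big)=\int_\Omega\Big(\tfrac12|v|^2\Div X-v\cdot\nabla X\,v\Big).
\end{equation}
We introduce the kinetic energy, energy, impulse and virial
\[
K=\tfrac12\int_\Omega|u|^2,\quad E=K+\sigma|\Gamma|+P|B|,\quad I=\oint\phi N,\quad W=\oint\phi\,x\cdot N.
\]

\begin{lem} \label{LCon}
The quantities $E$ and $I$ are constant, and $W'=-5K+2\sigma|\Gamma|+3P|B|$. Assume moreover that $\ell\to0$ as $t\uparrow T$, and that near $T$
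\begin{equation} \label{EUni}
\operatorname{diam}B\lesssim\ell,\qquad|\Gamma|\lesssim\ell^2,\qquad\oint\phi^2\lesssim\ell K .
\end{equation}
Then $K\to E>0$, $I=0$ and $W=5E\tau(1+o(1))$.
\end{lem}

\begin{proof}
Conservation of $E$ follows by multiplying \eqref{ENS} by $u$. For a fixed field $X$,
\begin{align*}
\frac d{dt}\oint\phi X\cdot N&=\oint\big(\partial_t\phi\,X\cdot N+u_N\Div(\phi X)\big)\\
&=\oint\Big((u\cdot X)u_N-\tfrac12|u|^2X\cdot N+\phi u_N\Div X+(P+\sigma H)X\cdot N\Big).
\end{align*}
We take $X$ constant and $X=x$, and use \eqref{ERel} and $\oint\phi u_N=-2K$. This gives the first assertions.

If $E=0$ the bubble does not move, so $E>0$. Under \eqref{EUni} we have $K\to E$ and $|I|\lesssim\ell^{3/2}E^{1/2}\to0$. Thus $I=0$ and $W$ does not depend on the origin. Consequently $|W|\lesssim\ell^{5/2}E^{1/2}\to0$, while $W'\to-5E$.
\end{proof}

For $E>0$, let $R(t)$ be the radius of the spherical solution with energy $E$ that collapses at time $T$:
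\begin{equation} \label{ERP}
2\pi R^3R'^2+4\pi\sigma R^2+\tfrac{4\pi}3PR^3=E,\qquad RR''+\tfrac32R'^2=-P-\frac{2\sigma}R .
\end{equation}
We set $q=-R^2R'$ and $\beta=-R'/R$. As $t\uparrow T$,
\begin{equation} \label{EAsy}
R^5\sim\frac{25}{8\pi}E\tau^2,\qquad\beta\sim\frac2{5\tau},\qquad\beta^2R^5\to\frac E{2\pi},\qquad\frac{\beta'}{\beta^2}\to\frac52 .
\end{equation}
The potential is $\phi_*=q/r$, the velocity is $u_*=-qx/r^3$, and the pressure is $p_*=P-q'/r-q^2/(2r^4)$. We regard them as defined for all $x\ne0$. By \eqref{ERP},
\begin{equation} \label{EPt}
\tilde p:=p_*+\frac{2\sigma}r=P\Big(1-\frac Rr\Big)+\frac{R'^2}2\Big(\frac Rr-\frac{R^4}{r^4}\Big).
\end{equation}
This function has the sign of $r-R$.

\section{Nearly round collapse} \label{SR}

In this section $B(t)$ shrinks to a point and is a $\delta$-round graph near $T$, with $\delta$ small. Implicit constants are absolute unless a dependence is indicated. All estimates are asserted for $t$ sufficiently close to $T$. In particular, the relative errors in \eqref{EAsy} and the ratio $(\sigma R^2+PR^3)/E$ are at most $\delta$.

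\subsection{Estimates in a thin layer}

We fix an orthonormal basis $\{Y\}$ of spherical harmonics and denote the degree of $Y$ by $j$.

\begin{lem} \label{LLay}
Let $\Gamma=\{r=h(\omega)\}$ with $|h/R-1|\le\epsilon\le1/2$ for some $R>0$. Set $\rho=(1+\epsilon)R$ and $\Lambda=\Omega\cap\BB_\rho$. Let $\psi$ be harmonic in $\Omega$ and vanish at infinity, and put $\cK=\frac12\int_\Omega|\nabla\psi|^2$. Then
\begin{equation} \label{ELay}
\int_\Lambda|\nabla\psi|\lesssim(\epsilon R^3\cK)^{1/2},\qquad R\,\|\psi(h\omega)-\psi(\rho\omega)\|^2\lesssim\epsilon\cK .
\end{equation}
If $\psi=\sum_Y\psi_Y(\rho/r)^{j+1}Y$ for $r\ge\rho$, then
\begin{equation} \label{EExp}
\rho\sum_Y(j+1)\psi_Y^2\le2\cK,\qquad\int_{r>\rho}\nabla\psi\cdot\nabla(r^{-j-1}Y)=(j+1)\rho^{-j}\psi_Y .
\end{equation}
\end{lem}

\begin{proof}
The estimates \eqref{ELay} follow from the Cauchy--Schwarz inequality, applied in $\Lambda$ and along rays. Green's formula in $\{r>\rho\}$ gives \eqref{EExp}.
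\end{proof}

\subsection{Rate and center of the collapse}

\begin{prop} \label{PRate}
The barycenter converges to a point, which we take as the origin. Let $R$ be given by \eqref{ERP}. Then $\Gamma=\{r=h\}$ with $h=R(1+\eta)$, and
\begin{equation} \label{ESmall}
|\eta|\lesssim\delta^{1/2},\qquad\nu:=N\cdot\omega\ge\tfrac25,\qquad\int_\Omega|u-u_*|^2\lesssim\delta^{1/4}E .
\end{equation}
\end{prop}

\begin{proof}
With $\xi,\varrho$ as in Definition~\ref{DR}, we have $|\bar x-\xi|+|\ell-\varrho|\lesssim\delta\ell$. If $|a-\xi|\lesssim\delta^{1/2}\ell$, then $N\cdot(x-a)\ge\frac25|x-a|$ on $\Gamma$. So $\Gamma$ is a radial graph about any such point $a$.

We apply Lemma~\ref{LLay} to $\phi$, with center $\bar x$, radius $\ell$ and $\epsilon=C\delta$. It gives \eqref{EUni}, so Lemma~\ref{LCon} applies. The mean of $\phi$ over $\partial\BB_\rho(\bar x)$ is $m/\rho$, where $m=-\ell^2\ell'$. By \eqref{EExp}, $|m|\lesssim(\ell E)^{1/2}$, and integration from $T$ gives $\ell^{5/2}\lesssim E^{1/2}\tau$. By \eqref{ELay},
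\[
W=\int_{S^2}\phi\,h^3\,d\omega=4\pi m\ell^2+O(\delta^{1/2}\ell^{5/2}E^{1/2}).
\]
Therefore $(\ell^5)'=-5m\ell^2=-\frac{25}{4\pi}E\tau(1+O(\delta^{1/2}))$. Comparing with \eqref{EAsy}, we obtain
\[
\ell=R(1+O(\delta^{1/2})),\qquad m=q(1+O(\delta^{1/2})).
\]

Next let $S=\partial\BB_\rho(\bar x)$, with outer normal $\omega$. The divergence theorem in $\Lambda$ gives
\[
\int_S\phi\,\omega=I+\int_\Lambda u,\qquad|B|\bar x'=\oint(x-\bar x)u_N=\rho\int_S\omega\,\partial_r\phi-\int_\Lambda u .
\]
Only harmonics of degree one contribute to the integrals over $S$, so $\rho\int_S\omega\,\partial_r\phi=-2\int_S\phi\,\omega$. Since $I=0$, we get $|B|\bar x'=-3\int_\Lambda u$. Hence $|\bar x'|\lesssim\delta^{1/2}R/\tau$. Thus $\bar x$ converges and stays within $C\delta^{1/2}R$ of its limit. This proves the first two claims in \eqref{ESmall}.

From now on Lemma~\ref{LLay} is used with center $0$, radius $R$ and $\epsilon=C\delta^{1/2}$. It yields
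\[
\int_\Omega u\cdot u_*=\frac{4\pi mq}\rho+O(\delta^{1/4}E)=2E+O(\delta^{1/4}E).
\]
Both $\int_\Omega|u|^2$ and $\int_\Omega|u_*|^2$ equal $2E+O(\delta^{1/2}E)$, and the last claim follows.
\end{proof}

\subsection{Relative energy and relative virial}

Put $\psi=\phi-\phi_*$, $v=\nabla\psi$, $z=(h^3-R^3)/3$, and
\[
\bA=\nabla\frac x{r^3}=\frac{\mathrm{Id}-3\omega\otimes\omega}{r^3},\qquad X=x-\frac{R^3x}{r^3}.
\]
On $\Gamma$ we have $\nu\,dS=h^2d\omega$, and therefore
\begin{equation} \label{EKin}
v_N\,dS=\partial_tz\,d\omega,\qquad X\cdot N\,dS=3z\,d\omega,\qquad p-p_*=-\tilde p-\sigma(H-2/r).
\end{equation}
We define
\[
\cK=\tfrac12\int_\Omega|v|^2,\qquad\cP=\int_{S^2}\int_R^h\tilde p\,r^2\,dr\,d\omega,\qquad\cT=\sigma\oint(1-\nu),
\]
\[
\cQ=\cK+\cP+\cT,\qquad\cC=\oint\psi\,X\cdot N=3\int_{S^2}\psi(h\omega)\,z\,d\omega .
\]
The three parts of $\cQ$ are nonnegative. By \eqref{EPt}, with $\zeta=z/R^3$,
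\begin{equation} \label{EPot}
\cP=R^3\int_{S^2}\big(PF_1(\zeta)+R'^2F_2(\zeta)\big)d\omega,
\end{equation}
where $F_1=\frac12\zeta^2+O(\zeta^3)$ and $F_2=\frac34\zeta^2+O(\zeta^3)$ are fixed smooth functions. Let $\cP_t$ denote the time derivative of \eqref{EPot} with $z$ held fixed.

\begin{lem} \label{LId}
As long as $\Gamma$ is a radial graph,
\begin{align}
\cQ'&=q\int_\Omega v\cdot\bA v+\cP_t+\sigma q\oint\frac{(1-\nu)(1+3\nu)}{r^3},\label{EQ}\\
\cC'&=-5\cK+R^3\int_\Omega v\cdot\bA v+3\int_{S^2}z\tilde p\,d\omega+\sigma\oint(1-\nu)\Big(2+(1+3\nu)\frac{R^3}{r^3}\Big).\label{EC}
\end{align}
\end{lem}

\begin{proof}
Since $\nabla u_*=-q\bA$, the difference of the two Euler equations is
\begin{equation} \label{Ev}
\partial_tv+(u\cdot\nabla)v=q\bA v-\nabla(p-p_*).
\end{equation}
Together with \eqref{EKin}, this gives
\[
\cK'=q\int_\Omega v\cdot\bA v-\oint\big(\tilde p+\sigma(H-2/r)\big)v_N,\qquad\cP'=\oint\tilde p\,v_N+\cP_t .
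\]
From $\cT=\sigma(|\Gamma|-\int h^2d\omega)$ we get $\cT'=\sigma\oint(H-2/r)u_N$. Moreover $\Div_\Gamma(x/r^3)=(3\nu^2-1)/r^3$, so
\begin{equation} \label{ECur}
\oint\Big(H-\frac2r\Big)\frac{x\cdot N}{r^3}=-\oint\frac{(1-\nu)(1+3\nu)}{r^3},\qquad\oint\Big(H-\frac2r\Big)x\cdot N=2\oint(1-\nu).
\end{equation}
Writing $u=v+u_*$ in $\cT'$ and adding, we obtain \eqref{EQ}.

Next, $\partial_t\psi=-u_*\cdot v-\frac12|v|^2-(p-p_*)$ and $h^2\partial_th=\partial_tz-q$. Hence
\[
\partial_t[\psi(h\omega,t)]=h^{-2}\,\partial_tz\,\partial_r\psi-\tfrac12|v|^2+\tilde p+\sigma(H-2/r).
\]
Since $3zh^{-2}\partial_r\psi=v\cdot X$, it follows that
\[
\cC'=3\oint\psi v_N+\oint\Big((v\cdot X)v_N-\tfrac12|v|^2X\cdot N\Big)+\oint\big(\tilde p+\sigma(H-2/r)\big)X\cdot N .
\]
The first term is $-6\cK$. As $\Div X=3$ and $\nabla X=\mathrm{Id}-R^3\bA$, the second is $\cK+R^3\int v\cdot\bA v$ by \eqref{ERel}. The third is evaluated by \eqref{EKin} and \eqref{ECur}.
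\end{proof}

We introduce the time $s=-\log R$, so that $ds=\beta\,dt$, and set $Q=\cQ/E$. By \eqref{ESmall} and \eqref{EPot},
\begin{equation} \label{EQs}
\cP\asymp E\|\eta\|^2,\qquad Q\lesssim\delta^{1/4}.
\end{equation}

\begin{prop} \label{PMon}
If $\delta$ is small, then
\[
\frac d{ds}\Big(\cQ-\frac\beta2\cC\Big)\ge\frac1{12}\cQ-2\beta|\cC| .
\]
\end{prop}

\begin{proof}
With $z$ fixed, the logarithmic derivatives of $R^3$, $\zeta^2$ and $R'^2$ with respect to $s$ are $-3$, $6$ and $3+O(\delta)$. The term with $P$ in \eqref{EPot} is of relative size $O(\delta)$. Hence $\cP_t/\beta$ and $3\int z\tilde p\,d\omega$ both equal $(6+O(\delta^{1/2}))\cP$. As $q=\beta R^3$, Lemma~\ref{LId} shows that the derivative in question is
\[
\frac52\cK+\frac{R^3}2\int_\Omega v\cdot\bA v+\big(3+O(\delta^{1/2})\big)\cP+\sigma\oint(1-\nu)\Big(\frac{(1+3\nu)R^3}{2r^3}-1\Big)-\frac{\beta'}{2\beta}\cC .
\]
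Since $v\cdot\bA v\ge-2|v|^2/r^3$, the first two terms add up to at least $(\frac12-O(\delta^{1/2}))\cK$. Since $\nu\ge2/5$, the surface term is at least $(\frac1{10}-O(\delta^{1/2}))\cT$. Finally $|\beta'|\le4\beta^2$ by \eqref{EAsy}.
\end{proof}

\subsection{Low spherical harmonics}

For $g=r^{-j-1}Y$ we define
\[
a_Y=R^{j-2}\int_{S^2}\int_R^hg\,r^2\,dr\,d\omega,\qquad b_Y=\frac{R^{j-2}}\beta\int_\Omega v\cdot\nabla g .
\]
In this subsection constants may depend on $j$. We have $a_Y=\int\eta Y\,d\omega+O(\|\eta\|^2)$ and $|a_Y|+|b_Y|\lesssim Q^{1/2}$.

\begin{lem} \label{LLow}
We have
\begin{equation} \label{ELow}
\frac d{ds}\begin{pmatrix}a_Y\\b_Y\end{pmatrix}=\begin{pmatrix}3&-1\\\frac32(j+1)&-\frac12\end{pmatrix}\begin{pmatrix}a_Y\\b_Y\end{pmatrix}+O(\delta^{1/8}Q^{1/2}).
\end{equation}
If $j=0$, then also $b_Y=\frac12a_Y+O(\delta^{1/8}Q^{1/2})$.
\end{lem}

\begin{proof}
By \eqref{EKin}, the time derivative of the integral in $a_Y$ is
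\[
-\int_\Omega v\cdot\nabla g-q\int_{S^2}\big(g(h\omega)-g(R\omega)\big)d\omega .
\]
Thus $da_Y/ds=-(j-2)a_Y-b_Y+(j+1)a_Y+O(\|\eta\|^2)$, which gives the first row.

By \eqref{Ev},
\begin{equation} \label{EMom}
\frac d{dt}\int_\Omega v\cdot\nabla g=\int_\Omega v\cdot\nabla^2g\,v+\int_\Omega v\cdot Z-\oint\tilde p\,\partial_Ng-\sigma\oint\Big(H-\frac2r\Big)\partial_Ng,
\end{equation}
where
\[
Z=\nabla^2g\,u_*+q\bA\nabla g=qr^{-3}\big((j+3)\nabla g-3\,\partial_rg\,\omega\big).
\]
We multiply \eqref{EMom} by $R^{j-2}\beta^{-2}$ and examine its four terms, using $\beta^2R^5\asymp E$.

The first term contributes $O(Q)$.

For the second, a direct computation gives $\Div Z=0$ and $Z\cdot\omega=jqr^{-3}\partial_rg$. Integration by parts then shows that
\[
\int_{r>\rho}v\cdot Z=\frac{jq}{\rho^3}\int_{r>\rho}v\cdot\nabla g .
\]
The integrals over the layer are estimated by \eqref{ELay}. The contribution is $jb_Y+O(\delta^{1/4}Q^{1/2})$.

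For the third, $\tilde p$ vanishes at $r=R$ and $g$ is harmonic, so
\[
\oint\tilde p\,\partial_Ng=\int_{S^2}\int_R^h\partial_r\tilde p\;\partial_rg\,r^2\,dr\,d\omega .
\]
Here $\partial_r\tilde p=\frac32\beta^2R(1+O(\delta^{1/2}))$ and $\partial_rg=-(j+1)g/r$. The contribution is $\frac32(j+1)a_Y+O(\delta^{1/2}Q^{1/2})$.

The fourth term equals $\sigma\oint(N\cdot\nabla^2g\,N+2N\cdot\nabla g/r)$. We replace $N$ by $\omega$, $dS$ by $h^2d\omega$, and then $h$ by $R$. The result is a multiple of $j\int Y\,d\omega=0$. Since $|N-\omega|^2=2(1-\nu)$, the error is at most a constant times
\[
\sigma R^{-j-3}\oint|N-\omega|+\sigma R^{-j-1}\|\eta\|\lesssim\sigma^{1/2}R^{-j-2}\cT^{1/2}+\sigma R^{-j-1}\|\eta\| .
\]
The contribution is $O((\sigma R^2/E)^{1/2}Q^{1/2})$.

Differentiating the factor $R^{j-2}/\beta$ adds $-(j-2+\frac52+O(\delta))b_Y$. With \eqref{EQs}, this proves the second row.

Finally, the two flows have the same energy. We subtract \eqref{ERP} from
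\[
E=\cK+\int_\Omega v\cdot u_*+\cT+\int_{S^2}\Big(\frac{q^2}{2h}+\sigma h^2+\frac P3h^3\Big)d\omega .
\]
For $Y=(4\pi)^{-1/2}$ the result is
\[
\sqrt{4\pi}\,\beta^2R^5\big(b_Y-\tfrac12a_Y\big)=O(\cQ+\delta E\|\eta\|),
\]
which is the last assertion.
\end{proof}

\subsection{Rigidity}

\begin{thm} \label{TRound}
The conclusion of Theorem~\ref{TMain} holds under assumption (ii).
\end{thm}

\begin{proof}
Fix a large integer $L$. We shall choose $\delta$ depending on $L$. Let $s_0$ be so large that the preceding estimates hold for $s\ge s_0$, and put $\bar Q=\sup_{s\ge s_0}Q<\infty$.

The matrix in \eqref{ELow} has trace $5/2$ and determinant $3j/2$. Its eigenvalues are $1$ and $3/2$ for $j=1$, and have real part $5/4$ for $j\ge2$. For $j=0$, Lemma~\ref{LLow} gives $da_Y/ds=\frac52a_Y+O(\delta^{1/8}Q^{1/2})$. All $a_Y$ and $b_Y$ are bounded, so we may integrate from $s=\infty$. We find
\[
\sum_{j\le L}(a_Y^2+b_Y^2)\le C_L\delta^{1/4}\bar Q\qquad(s\ge s_0).
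\]
By \eqref{ELay} and \eqref{EExp}, $R\psi_Y^2\le C_L(Eb_Y^2+\delta^{1/2}\cK)$ for $j\le L$. Using \eqref{EExp} for $j>L$, and \eqref{ELay} once more, we obtain
\[
R\,\|\psi(h\omega)\|^2\le(CL^{-1}+C_L\delta^{1/4})E\bar Q .
\]
Now $\beta|\cC|\lesssim\beta R^3\|\psi(h\omega)\|\,\|\eta\|$. Choosing first $L$ large and then $\delta$ small, we therefore have
\[
\beta|\cC|\le\kappa E\bar Q,\qquad\kappa=1/100 .
\]

Let $F=(\cQ-\beta\cC/2)/E$. Then $|F-Q|\le\kappa\bar Q$, and Proposition~\ref{PMon} gives
\[
dF/ds\ge F/12-3\kappa\bar Q .
\]
If $F>36\kappa\bar Q$ at some time, then $F$ grows exponentially. But $F$ is bounded. Hence $\bar Q\le37\kappa\bar Q$, that is, $\bar Q=0$. The solution is therefore spherical near $T$.

It remains to go back in time. Suppose the solution is spherical on $[t_1,T)$ with $t_1>0$. We continue $R$ to the left of $t_1$ by the second equation in \eqref{ERP}. Near $t_1$ the surface is a radial graph of small slope, and \eqref{EQ} gives $|\cQ'|\le C(\cQ+\|z\|^2)$. If $\sigma=0$, then $P+R'^2>0$ because $E>0$, so $\|z\|^2\le C\cP$. If $\sigma>0$, we extend $z$ radially with a cut-off and get
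\[
\Big|\frac d{dt}\|z\|^2\Big|=2\Big|\oint z\,v_N\Big|\le C\|z\|_{H^1(S^2)}\cK^{1/2}\le C(\cQ+\|z\|^2).
\]
In both cases Gronwall's inequality shows that the solution is spherical near $t_1$. By continuity it is spherical on $[0,T)$.
\end{proof}

\section{Collapse with an asymptotic shape} \label{SA}

\subsection{Self-similar profiles}

The following overdetermined problem describes self-similar collapse with conserved energy. No assumption is made on the topology of the profile or on the position of the origin.

\begin{prop} \label{PSer}
Let $D\subset\R^3$ be a nonempty bounded open set with smooth boundary $\Sigma$ and connected exterior. Let $\Phi$ be harmonic outside $D$, smooth up to $\Sigma$, and zero at infinity. Put $w=\nabla\Phi+y$, and assume
\[
w\cdot N=0,\qquad\Phi=|y|^2-|w|^2\qquad\text{on }\Sigma .
\]
Then $D$ is a ball centered at the origin.
\end{prop}

\begin{proof}
The function
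\begin{equation} \label{EPs}
\varpi=\tfrac12(|y|^2-|w|^2-\Phi)=-\tfrac12\Phi-y\cdot\nabla\Phi-\tfrac12|\nabla\Phi|^2
\end{equation}
vanishes on $\Sigma$ and at infinity, and $\Delta\varpi=-|\nabla^2\Phi|^2$. Since $\int_\Sigma\partial_N\Phi=-3|D|$, we have $\nabla^2\Phi\not\equiv0$. By Hopf's lemma, $\partial_N\varpi>0$ on $\Sigma$.

Let $\rho=\min_\Sigma|y|$ be attained at $y_0$, and let $\Psi=\Phi+|y|^2/2$. On $\Sigma$ we have
\[
w=\nabla_\Sigma\Psi,\qquad\Psi=\tfrac32|y|^2-|\nabla_\Sigma\Psi|^2 .
\]
Evaluating at a minimum point of $\Psi|_\Sigma$ gives $\min_\Sigma\Psi\ge\frac32\rho^2\ge\Psi(y_0)$. Thus $y_0$ is itself a minimum point, so $w(y_0)=0$ and $\Phi(y_0)=\rho^2$. By \eqref{EPs}, $\nabla\varpi(y_0)=\frac32y_0$, and hence $y_0\cdot N(y_0)>0$. It follows that $\rho>0$ and $\BB_\rho\subset D$.

Now $G=\Phi-\rho^3/|y|$ is harmonic outside $D$ and vanishes at infinity. Set $e=|y|-\rho^3/|y|^2$, so that $0\le e<|y|$ on $\Sigma$. Then
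\begin{equation} \label{EG}
\nabla G=w-e\,\frac y{|y|},\qquad G=e|y|-|w|^2\quad\text{on }\Sigma .
\end{equation}
If $G$ took a negative value, it would attain a negative minimum on $\Sigma$. At that point $\nabla_\Sigma G=0$. Since $w$ is tangential, $|w|\le e$ there, and so $G\ge e(|y|-e)\ge0$. This is a contradiction, and therefore $G\ge0$.

At $y_0$ both $G$ and $\nabla G$ vanish. Hopf's lemma gives $G\equiv0$. By \eqref{EG}, $|w|=e$ and $e(|y|-e)=0$ on $\Sigma$. Hence $|y|=\rho$ on $\Sigma$.
\end{proof}

\subsection{Blow-up limit}

\begin{prop} \label{PLim}
Under assumption (i) of Theorem~\ref{TMain}, the set $B_\infty$ is a ball.
\end{prop}

\begin{proof}
We rescale by
\[
y=\frac{x-\bar x}\ell,\quad ds=\ell^{-5/2}dt,\quad\phi=\ell^{-1/2}\Phi(y,s),\quad\alpha=-\ell^{3/2}\ell',\quad c=\ell^{3/2}\bar x',
\]
and mark the rescaled sets by a hat. Put $U=\nabla\Phi$ and $w=U+\alpha y-c$. Then $\frac12\int_{\hat\Omega}|U|^2=K$, the surface $\hat\Gamma$ has normal velocity $w\cdot N$, and
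\begin{equation} \label{ESc}
\partial_sU+\tfrac32\alpha U+(w\cdot\nabla)U+\nabla\hat p=0,\qquad\hat p=-P\ell^3-\sigma\ell^2\hat H\ \text{ on }\hat\Gamma .
\end{equation}

The domains $\hat\Omega$ are uniformly Lipschitz. So $\Phi$ has an extension which is bounded in $\dot H^1(\R^3)\subset L^6$, and \eqref{EUni} holds. For $\chi\in C_c^\infty(\R^3)$ we have $\int_{\hat\Gamma}\chi U\cdot N=-\int_{\hat\Omega}U\cdot\nabla\chi$. Taking $\chi=1$ and $\chi=y_i$ near $\hat\Gamma$ shows that $\alpha$ and $c$ are bounded. In particular $s\to\infty$ as $t\uparrow T$. By Lemma~\ref{LCon}, the bounded function
\[
\hat W=\ell^{-5/2}W=\int_{\hat\Gamma}\Phi\,y\cdot N
\]
is eventually positive and satisfies
\begin{equation} \label{EW}
d\hat W/ds=\tfrac52\alpha\hat W-5E+o(1).
\end{equation}

\noindent{\bf The weak limit.}
We translate $s$ by a sequence tending to infinity. Along a subsequence, $(\Phi,\alpha,c)$ converges weakly-$*$ in $L^\infty(\R;\dot H^1\times\R\times\R^3)$ to some $(\Phi_\infty,\alpha_\infty,c_\infty)$, and $\hat W$ converges locally uniformly to some $\hat W_\infty\ge0$. Boundary integrals of the form $\int_{\hat\Gamma}\Phi Z\cdot N=\int_{\hat B}\Div(\Phi Z)$ pass to the weak limit, because $\hat B\to B_\infty$. In the identity
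\[
\frac d{ds}\int_{\hat B}\chi=-\int_{\hat\Omega}U\cdot\nabla\chi+\int_{\hat\Gamma}\chi\,(\alpha y-c)\cdot N,
\]
the left side tends to zero in distributions. Hence, for almost every $s$, the function $\Phi_\infty$ is the decaying solution of the exterior Neumann problem with data $(c_\infty-\alpha_\infty y)\cdot N$. It also has zero impulse.

Let $\Phi^e$ be the solution with data $e\cdot N$, where $e\in\R^3$. Then $\int_{\partial B_\infty}\Phi^e\,e\cdot N=-\int|\nabla\Phi^e|^2<0$ for $e\ne0$. So there is exactly one $y_*\in\R^3$ for which the solution $\Phi_*$ with data $(y_*-y)\cdot N$ has zero impulse. It follows that
\[
c_\infty=\alpha_\infty y_*,\qquad\Phi_\infty=\alpha_\infty\Phi_*,\qquad\hat W_\infty=\alpha_\infty J,
\]
where $J=\int|\nabla\Phi_*|^2>0$, the integral being over the exterior of $B_\infty$.

\medskip
\noindent{\bf No energy is lost.}
In the limit, \eqref{EW} becomes
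\[
J\,d\alpha_\infty/ds=\tfrac52J\alpha_\infty^2-5E .
\]
The only bounded nonnegative solution on $\R$ is the constant $\alpha_\infty=(2E/J)^{1/2}$. The weak limit therefore has kinetic energy $\frac12\alpha_\infty^2J=E=\lim K$. Consequently $1_{\hat\Omega}U$ converges strongly in $L^2_{\rm loc}(\R;L^2(\R^3))$.

\medskip
\noindent{\bf The pressure condition.}
For $a\in B_\infty$ let $Z=\nabla|y-a|^{-1}$. Since $\Div w=3\alpha$, equation \eqref{ESc} gives
\[
\frac d{ds}\int_{\hat\Omega}U\cdot Z=\int_{\hat\Omega}\Big(\tfrac32\alpha U\cdot Z+U\cdot(w\cdot\nabla)Z\Big)-\int_{\hat\Gamma}\big(P\ell^3Z\cdot N+\sigma\ell^2\Div_{\hat\Gamma}Z\big).
\]
The last integral tends to zero. The left side tends to zero in distributions, because the limit does not depend on $s$. The remaining integral passes to the limit by strong convergence.

The function $\Phi_*$ is smooth up to the boundary, and the limit of $w$ is tangential, so we can integrate by parts. Moving the origin to $y_*$, we obtain
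\[
\int_{\partial B_\infty}\varpi\,\partial_N|y-a|^{-1}\,dS=0\qquad\text{for all }a\in B_\infty,
\]
where $\varpi$ is given by \eqref{EPs} with $\Phi=\Phi_*$. Thus the double layer potential of $\varpi$ vanishes in $B_\infty$. Its normal derivative has no jump, so it vanishes outside as well, by uniqueness for the exterior Neumann problem. The jump relation gives $\varpi=0$ on $\partial B_\infty$. Proposition~\ref{PSer} now applies to $\Phi_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TMain}]
Case (ii) is Theorem~\ref{TRound}. In case (i), Proposition~\ref{PLim} shows that the rescaled surfaces converge to a sphere in $C^1$, so (ii) holds.
\end{proof}

\section{Instability in viscous fluid} \label{SV}

We now allow $\mu\ge0$ and arbitrary vorticity. All constants in this section are uniform in $(q_0,P)$ subject to \eqref{EUnit}.

\subsection{Construction of an approximate solution}

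Let $R(\theta)$ solve $RR''+\frac32R'^2=-P$ with $R(0)=1$ and $R'(0)=-q_0$. Then $R^3(R'^2+\frac23P)=1$, and $R$ vanishes at a time $T_*\asymp1$. In this section we set
\[
\tau=T_*-\theta,\qquad s=\log(T_*/\tau),\qquad\gamma=-\tau R'/R,\qquad\hat P=P\tau^2/R^2 .
\]
The formula $\tau=\int_0^R(\varrho^{-3}-\frac23P)^{-1/2}d\varrho$ gives
\begin{equation} \label{ECoef}
R^5\asymp\tau^2,\qquad\hat P+\gamma^2\asymp1,\qquad|\gamma-\tfrac25|+\hat P\lesssim e^{-6s/5}.
\end{equation}
Also $\partial_s\gamma=\hat P-\gamma+\frac52\gamma^2$ and $\partial_s\hat P=(2\gamma-2)\hat P$. So all $s$-derivatives of $\gamma$ and $\hat P$ are bounded.

Let $\eta(s)$ and $\chi(s)$ be finite sums of spherical harmonics. Let $\chi^\sharp$ be the harmonic extension of $\chi$ to $\R^3\setminus\{0\}$ which vanishes at infinity. With $y=x/R$, we define
\[
\Phi=\frac\gamma{|y|}+\chi^\sharp,\qquad U=\frac R\tau\nabla_y\Phi,\qquad\lambda=1+\frac1{4\pi}\int_{S^2}\eta\,d\omega .
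\]
The physical time is given by $dt=\lambda\,d\theta$ and $t(0)=0$. The factor $\lambda$ removes a resonance caused by shifting the collapse time. For $x\ne0$, the field $U$ solves the Euler equations exactly, with pressure $p^a=R^2\tau^{-2}\varpi$, where
\[
\varpi=\hat P-\tfrac12|\nabla\Phi|^2-\lambda^{-1}\big(\partial_s\Phi+(1-2\gamma)\Phi+\gamma y\cdot\nabla\Phi\big).
\]
Put $d=|y|-1-\eta$ and $\mathcal D=\partial_s+(\gamma y+\lambda\nabla\Phi)\cdot\nabla$. The field $\mathcal D$ is $\lambda\tau(\partial_t+U\cdot\nabla_x)$ written in the new variables. The free boundary conditions for $\mu=\sigma=0$ read
\begin{equation} \label{EFB}
\mathcal Dd=0,\qquad\varpi=0\qquad\text{on }\{d=0\}.
\end{equation}
They hold for $\eta=\chi=0$, in which case $\varpi$ equals
\begin{equation} \label{EP0}
\varpi_0=\hat P(1-|y|^{-1})+\tfrac12\gamma^2(|y|^{-1}-|y|^{-4}).
\end{equation}
We write $A=\varepsilon e^{s/2}$, so that $A\asymp\varepsilon R^{-5/4}$.

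\begin{lem} \label{LApp}
Let $M\ge4$ be an integer. There are $\eta=\sum_{k=1}^{M-1}\varepsilon^k\eta_k$ and $\chi=\sum_{k=1}^{M-1}\varepsilon^k\chi_k$, with values in a fixed finite-dimensional space of spherical harmonics, with the following properties.
\begin{enumerate}
\item[(i)] $\eta(0)=\varepsilon f$ and $\chi(0)=0$. The functions $\eta_k$, $\chi_k$ and their $s$-derivatives are $O(e^{ks/2})$.
\item[(ii)] While $A$ is small, the errors in \eqref{EFB} and their first derivatives in $(s,\omega)$ are $O(A^M)$.
\item[(iii)] $\eta_1$ contains only harmonics of degree at least two. Every interval of length one in $[0,\infty)$ contains a point $s$ with $\|\eta_1(s)\|\ge ce^{s/2}$.
\end{enumerate}
The constants depend only on $f$, $M$ and the number of derivatives.
\end{lem}

\begin{proof}
For $\eta=aY$ and $\chi=bY$, the linearization of \eqref{EFB} is
\begin{equation} \label{ELin}
\begin{aligned}
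\partial_sa&=3\gamma a-(j+1)b-\gamma a\,1_{j=0},\\
\partial_sb&=(\hat P+\tfrac32\gamma^2)a+(2\gamma-1)b+(\hat P-\tfrac12\gamma^2)a\,1_{j=0}.
\end{aligned}
\end{equation}
By \eqref{ECoef}, the matrix of this system converges exponentially. For $j\ge1$ the limit has trace $1$ and determinant $6j/25$. Its eigenvalues are $2/5$ and $3/5$ for $j=1$, and are non-real with real part $1/2$ for $j\ge2$. For $j=0$ they are $0$ and $3/5$. In all cases they are distinct. By Gronwall's inequality, the propagator from $s'$ to $s\ge s'$ is bounded by $C_je^{3(s-s')/5}$. For $j\ge2$, the same argument in both time directions gives
\[
|(a,b)(s)|\asymp e^{s/2}|(a,b)(0)| .
\]

Let $(\eta_1,\chi_1)$ solve \eqref{ELin} with data $(f,0)$. We expand \eqref{EFB} in powers of $\varepsilon$. Finite sums of spherical harmonics are closed under products and under scalar products of gradients. So at order $k\ge2$ we obtain \eqref{ELin} for finitely many $Y$, with a source which is a polynomial in the earlier terms and their derivatives. By induction the source is $O(e^{ks/2})$. We solve with zero initial data. Since $k/2>3/5$, Duhamel's formula gives the bounds in (i), and those for the derivatives follow from the equations. Taylor's formula gives (ii).

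For (iii), take a nonzero component $(a,b)$ of $(\eta_1,\chi_1)$. Suppose $|a|\le\kappa e^{s/2}$ on an interval of length one. As $|\partial_s^2a|\lesssim e^{s/2}$, interpolation and the first equation in \eqref{ELin} give $|b|\lesssim\kappa^{1/2}e^{s/2}$ there. For small $\kappa$ this contradicts the lower bound on $|(a,b)|$.
\end{proof}

\begin{lem} \label{LTay}
There is an absolute constant $C_0$ such that, if $A\le A_0(f,M)$, then $|\nabla_xU|\le C_0/\tau$ for $|y|\ge1/2$. Moreover, for $1/2\le|y|\le2$,
\begin{equation} \label{ETay}
\varpi\operatorname{sign}d\ge\frac{|d|}{C_0}-CA^M,\qquad\big|\mathcal D\varpi+(2-2\gamma)\varpi\big|\le C_0|\varpi|+CA^M,
\end{equation}
where $C=C(f,M)$.
\end{lem}

\begin{proof}
On the shell, $\Phi$ and $\varpi$ differ from $\gamma/|y|$ and $\varpi_0$ by $O(A)$ in $C^2$ with respect to $(y,s)$. The same holds for $\nabla^2\Phi$ in $L^\infty(|y|\ge1/2)$. If $A_0$ is small, these quantities therefore obey absolute bounds.

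By \eqref{EP0} and \eqref{ECoef}, $\varpi_0/(|y|-1)\asymp1$ on the shell. Hence $\partial_r\varpi$ is bounded below near $|y|=1$, and $|\varpi|$ is bounded below elsewhere. Since $\varpi=O(A^M)$ on $\{d=0\}$, the first inequality follows.

By Lemma~\ref{LApp} (ii), the field $\mathcal D$ is tangent to $\{d=0\}$ up to $O(A^M)$. So $\mathcal D\varpi=O(A^M)$ there. The mean value theorem along rays bounds the left side of the second inequality by an absolute multiple of $|d|$, plus $CA^M$. We conclude by the first inequality, after enlarging $C_0$.
\end{proof}

\subsection{Comparison with the exact solution}

We can now state the detailed form of Theorem~\ref{TVis}. It says that the linear theory describes the bubble, in measure, until the amplitude reaches a fixed size. No quantitative regularity of the solution is required.

\begin{thm} \label{TApp}
There is an absolute constant $M$ such that the following holds, with $A_0$ and $C$ depending only on $f$. Consider a solution of \eqref{ENS} satisfying \eqref{EUnit} and \eqref{EData}. On any interval $[0,t_1]$ on which
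\begin{equation} \label{ETrap}
A\le A_0\qquad\text{and}\qquad\BB_{R/2}\subset B(t)\subset\BB_{2R},
\end{equation}
we have
\begin{equation} \label{EMeas}
\big|B(t)\,\triangle\,\{|x|<R(1+\varepsilon\eta_1)\}\big|\le CA^2R^3 .
\end{equation}
\end{thm}

\begin{proof}
Put $v=u-U$ and
\[
\cP=\int_{B\setminus\BB_{R/2}}(p^a)_++\int_{\Omega\cap\BB_{2R}}(p^a)_-,\qquad\cQ=\frac12\int_\Omega|v|^2+\cP+\sigma|\Gamma| .
\]
In $\Omega$ we have $\partial_tv+(u\cdot\nabla)v+(v\cdot\nabla)U=\Div\mathbb S(u,p)+\nabla p^a$. Both pressures equal $P$ at infinity. Hence
\[
\frac d{dt}\,\frac12\int_\Omega|v|^2=-\int_\Omega v\cdot\nabla U\,v-2\mu\int_\Omega\mathbb D(u):\mathbb D(v)-\oint(\sigma H+p^a)v_N .
\]
The viscous term is at most $\frac\mu2\int_\Omega|\nabla U|^2\lesssim\mu R^3/\tau^2\lesssim\mu/\tau$. Next,
\[
\frac d{dt}\sigma|\Gamma|=\sigma\oint Hv_N+\sigma\oint\Div_\Gamma U .
\]
By \eqref{ETay}, $p^a$ is negative near $|y|=1/2$ and positive near $|y|=2$. So the artificial boundaries do not contribute to $\cP'$. Since $\Div U=0$, the transport formula gives
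\[
\cP'\le\oint p^av_N+\int_{\mathcal M}\big|(\partial_t+U\cdot\nabla)p^a\big|,
\]
where $\mathcal M$ is the part of the shell on which the integrands of $\cP$ are nonzero. Here
\[
\lambda\tau(\partial_t+U\cdot\nabla)p^a=R^2\tau^{-2}\big(\mathcal D\varpi+(2-2\gamma)\varpi\big).
\]

When we add the three relations, the boundary terms containing $v_N$ cancel. We use Lemma~\ref{LTay}, $dt=\lambda\tau\,ds$ and $R^5\asymp\tau^2$, and arrive at
\[
d\cQ/ds\le C_1\cQ+C(A^M+\mu),
\]
where $C_1$ is an absolute constant. In particular $C_1$ does not depend on $M$ or $f$. We fix an integer $M\ge4$ with $M>2C_1$.

At $t=0$ we have $U=-q_0x/|x|^3$ and $B=\{d<0\}$. So \eqref{EData} and \eqref{ETay} give $\cQ(0)+\mu\le C\varepsilon^M$. Gronwall's inequality yields $\cQ\le CA^M$. By the first inequality in \eqref{ETay},
\[
\int_{(B/R)\triangle\{d<0\}}|d|\,dy\le CA^M .
\]
The set $\{|d|\le A^{M/2}\}$ has measure $O(A^{M/2})$. Hence $(B/R)\triangle\{d<0\}$ has measure $O(A^{M/2})$, which is $O(A^2)$. Since $\eta=\varepsilon\eta_1+O(A^2)$, this proves \eqref{EMeas}.
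\end{proof}

\subsection{Loss of roundness}

\begin{proof}[Proof of Theorem~\ref{TVis}]
Constants may depend on $f$. We shall decrease $A_0$, and then choose $\delta$ and $\varepsilon_0$ small compared with $A_0$. Let $s_1\ge1$ be defined by $\varepsilon e^{s_1/2}=A_0$.

Suppose that \eqref{ETrap} holds up to some time $t\le t_1$. The set $B(t)/R$ is $\delta$-round, so it differs from its inner ball $\BB'$ by measure $O(\delta)$. By \eqref{EMeas}, the center and the radius of $\BB'$ are within $O(A+\delta)$ of $0$ and $1$. Hence $\BB_{3R/4}\subset B(t)\subset\BB_{3R/2}$. By continuity, \eqref{ETrap} therefore holds as long as $t\le t_1$ and $s\le s_1$.

On this interval $\partial\BB'$ is the graph of $1+e(\omega)+O((A+\delta)^2)$, where $e$ contains only harmonics of degree at most one. By \eqref{EMeas},
\[
\|\varepsilon\eta_1-e\|_{L^1(S^2)}\le C(\delta+A^2).
\]
The function $\eta_1$ lies in a fixed finite-dimensional space and is orthogonal to $e$. Testing against $\eta_1$ gives $\varepsilon\|\eta_1\|\le C(\delta+A^2)$.

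If $t_1\ge t(s_1)$, we apply Lemma~\ref{LApp} (iii) on $[s_1-1,s_1]$ and obtain $cA_0\le C(\delta+A_0^2)$. This is false for our choice of $A_0$ and $\delta$. Thus $t_1<t(s_1)$, and \eqref{ETrap} gives
\[
\ell(t_1)\ge\tfrac12R|_{s=s_1}\ge c(\varepsilon/A_0)^{4/5}.\qedhere
\]
\end{proof}

Finally we fix $\mu>0$, $\sigma\ge0$ and $P\ge0$. The radius $R_\mu(t)$ of a spherical solution of \eqref{ENS} satisfies
\[
R_\mu R_\mu''+\tfrac32R_\mu'^2+(4\mu R_\mu'+2\sigma)/R_\mu+P=0 .
\]
We call a collapse at time $T$ \emph{inertial} if $R_\mu R_\mu'\to-\infty$. This is the regime of large initial Reynolds number in \cite{Z}.

\begin{cor} \label{CVis}
Consider an inertial spherical collapse, and let $f,\delta,c,\varepsilon_0$ be as in Theorem~\ref{TVis}. For each $\varepsilon\in(0,\varepsilon_0]$, the following holds for all $t_0$ sufficiently close to $T$. Replace the bubble at time $t_0$ by $\{|x|<R_\mu(t_0)(1+\varepsilon f)\}$ and keep the radial velocity field, up to a sufficiently small error in $L^2$. Then the new solution cannot remain smooth and $\delta$-round until $\ell$ has fallen below $c\,\varepsilon^{4/5}R_\mu(t_0)$.
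\end{cor}

\begin{proof}
We take $R_0=R_\mu(t_0)$ as the unit of length and $c_0=(R_\mu'(t_0)^2+\frac23P)^{1/2}$ as the unit of speed. Then \eqref{EUnit} holds. The rescaled coefficients are $\mu/(R_0c_0)$ and $\sigma R_0/(R_0c_0)^2$, and both tend to zero as $t_0\uparrow T$. So \eqref{EData} is satisfied, and Theorem~\ref{TVis} applies.
\end{proof}

\end{document}
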